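\documentclass[11pt,letterpaper]{amsart}

\usepackage{amsmath,amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}

\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}

\title{On orthogonal exponentials on the disk and subset sums}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a short pigeonhole proof that a family of pairwise orthogonal exponentials on the unit disk has $O(\log^2 R)$ frequencies in $[-R,R]^2$. In particular, this recovers the bound $R^{3/5+\varepsilon}$ of Zakharov \cite{Z}. The only input is the classical asymptotic formula for Bessel zeros. A separate elementary argument then shows that the size of such a family is bounded by an absolute constant.
\end{abstract}

\maketitle

\section{Introduction}

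Let $A\subset\R^2$ be a set of frequencies for which the functions $e^{2\pi i x\cdot a}$, $a\in A$, are orthogonal to each other on the unit disk $D$. Since $\widehat{1_D}(\xi)=J_1(2\pi|\xi|)/|\xi|$, this means that
\begin{equation}\label{eq:dist}
|a-b|\in\{r_1,r_2,\ldots\}\quad\text{for all distinct }a,b\in A,
\end{equation}
where $2\pi r_n$ is the $n$-th positive zero of the Bessel function $J_1$. How many points can such a set have?

The problem goes back to Fuglede's work on spectral sets \cite{F74}, and he expected the answer to be $3$. The set $A$ is always finite \cite{F01,IR}, but the known estimates for $|A\cap[-R,R]^2|$ grow with $R$. Iosevich and Jaming \cite{IJ} obtained $O(R)$. Iosevich and Kolountzakis \cite{IK} obtained $O(R^{2/3})$ by studying the points of $A$ in thin strips and near hyperbolas. Zakharov \cite{Z} combined their results with a discretized slicing theorem and reached $O_\varepsilon(R^{3/5+\varepsilon})$. Recently, Binyamini, Kiro, Kozma and Pila \cite{BKKP} proved $O_\varepsilon(R^\varepsilon)$ using o-minimal point counting and an Ax--Schanuel theorem for Bessel functions. We also note that $O(R^{1/2})$ can be deduced from Konyagin's Fourier-analytic bound for sets whose distances stay away from the integers \cite{K} (see also \cite{GM}).

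The main purpose of this note is to give a very short proof of Zakharov's theorem, in a stronger form, which uses none of these results.

\begin{theorem}\label{thm}
If $A\subset\R^2$ satisfies \eqref{eq:dist} and $R\ge1$, then $|A\cap[-R,R]^2|\lesssim\log^2(2R)$. In particular, $|A\cap[-R,R]^2|\lesssim R^{3/5+\varepsilon}$ for every $\varepsilon>0$.
\end{theorem}

The one fact we quote is McMahon's expansion \cite[9.5.12]{AS}. In our normalization it reads
\begin{equation}\label{eq:mcmahon}
8r_n=m-\frac{6}{\pi^2m}+\frac{6}{\pi^4m^3}+O(m^{-5}),\qquad m=4n+1.
\end{equation}
Squaring it, we get
\begin{equation}\label{eq:square}
64r_n^2+\alpha=m^2+O(r_n^{-2}),\qquad\text{where }\alpha=\frac{12}{\pi^2}=1.215\ldots
\end{equation}

Here is the idea of the proof. By \eqref{eq:square}, the number $64|a-b|^2+\alpha$ is nearly an integer when $a,b\in A$ are far apart, and it is not when $a=b$. So if we add up the polynomials $64|x-a|^2+\alpha$ over a subset of $k$ well-separated points of $A$, we can read off the subset from the values of the sum modulo $1$. This gives $2^k$ well-separated polynomials in a four-dimensional space, where there is room for only $(kR)^{O(1)}$ of them.

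The complete proof of Theorem \ref{thm} is in Sections \ref{sec:prelim} and \ref{sec:proof}. In Section \ref{sec:uniform}, which is not needed for Theorem \ref{thm}, we push the idea further and remove the dependence on $R$. Whether this is possible was left open in \cite{IK,BKKP}.

\begin{theorem}\label{thm2}
There is an absolute constant $C$ such that $|A|\le C$ for every $A\subset\R^2$ satisfying \eqref{eq:dist}.
\end{theorem}

The earlier work closest in method is that of Iosevich and Jaming \cite[Section 2.2]{IJ}. They also consider the expansion of $r_n^2$, and use its constant term to prove $|A|\le3$ in the model where the error term is deleted. Playing congruences for squared distances against a dimension bound goes back at least to Graham, Rothschild and Straus \cite{GRS}, and attaching a polynomial to each point is familiar from the study of two-distance sets \cite{LRS}. We replace the exact linear algebra of these arguments by the standard count behind Siegel's lemma and the bound for sets with distinct subset sums, which tolerates errors. Unlike \cite{Z}, we make no claim about general sets with robustly sum-free distances, since we rely on \eqref{eq:square}.

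We write $X\lesssim Y$ or $X=O(Y)$ if $|X|\le CY$ for an absolute constant $C$, and $\|y\|$ for the distance from $y\in\R$ to the nearest integer. A set is \emph{$t$-separated} if its distinct points are at distance at least $t$.

\section{Preliminaries}\label{sec:prelim}

To a point $a\in\R^2$ we attach the polynomial
\[
F_a(x)=64|x-a|^2+\alpha .
\]
It is a linear combination of $|x|^2$, $x_1$, $x_2$ and $1$, and $\|F_a(a)\|=\|\alpha\|>1/5$.

\begin{prop}\label{prop}
Let $R\ge1$ and let $B\subset[-R,R]^2$ be a set of $k$ points such that $\|F_a(b)\|\le\frac1{10k}$ for all distinct $a,b\in B$. Then $k\le C_1\log(2R)$, where $C_1$ is an absolute constant.
\end{prop}

\begin{proof}
For $S\subset B$ put $P_S=\sum_{a\in S}F_a$. Given two different subsets $S$ and $T$, pick a point $b$ lying in exactly one of them. Then $P_S(b)-P_T(b)$ is the sum of $\pm\alpha$ and fewer than $k$ terms $\pm F_a(b)$ with $a\ne b$. Hence
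\[
|P_S(b)-P_T(b)|\ge\|P_S(b)-P_T(b)\|>\frac15-\frac1{10}=\frac1{10}.
\]
As $|b|^2+|b_1|+|b_2|+1\le5R^2$, one of the four coefficients of $P_S-P_T$ exceeds $1/(50R^2)$ in absolute value.

The coefficient vectors of all the $P_S$ lie in a cube of side $O(kR^2)$ in $\R^4$. Cover it by $O(k^4R^{16})$ cubes of side $1/(50R^2)$. We have just seen that different subsets land in different cubes. So $2^k\lesssim k^4R^{16}$, which gives $k\lesssim\log(2R)$.
\end{proof}

\section{Proof of Theorem \ref{thm}}\label{sec:proof}

By \eqref{eq:dist} and \eqref{eq:square}, there is an absolute constant $C_0\ge1$ such that
\begin{equation}\label{eq:near}
\|F_a(b)\|\le C_0|a-b|^{-2}\quad\text{for all distinct }a,b\in A.
\end{equation}
Put $k=\lfloor C_1\log(2R)\rfloor+1$ and $t=(10C_0k)^{1/2}$, and let $B$ be a maximal $t$-separated subset of $A\cap[-R,R]^2$. Then $|B|<k$, since by \eqref{eq:near} any $k$ points of $B$ would contradict Proposition \ref{prop}.

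By maximality, the disks of radius $t$ centered at the points of $B$ cover $A\cap[-R,R]^2$. Each of them contains $O(t^2)$ points of $A$, because $A$ is $r_1$-separated. Therefore
\[
|A\cap[-R,R]^2|\lesssim kt^2\lesssim k^2\lesssim\log^2(2R),
\]
and the theorem is proved. \qed

\medskip
\noindent{\bf Remark.} For the unit ball in $\R^d$, $d\ge2$, McMahon's expansion gives \eqref{eq:square} with $m=4n+d-1$ and $\alpha=4(d^2-1)/\pi^2\notin\Z$. The polynomials $F_a$ now have $d+2$ coefficients, and the same proof, with constants depending on $d$, gives $|A\cap[-R,R]^d|\le C(d)\log^{1+d/2}(2R)$.

\section{Proof of Theorem \ref{thm2}}\label{sec:uniform}

Let $A$ satisfy \eqref{eq:dist}. We rule out two kinds of configurations in $A$: many points whose distances are polynomially related, and eight points whose distances grow very quickly. We then show that any large set contains one of the two. The first lemma is a weighted form of Proposition \ref{prop}.

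\begin{lemma}\label{lem1}
If $t$ exceeds an absolute constant, then $A$ does not contain $600$ points with all pairwise distances in $[t,t^{16}]$.
\end{lemma}

\begin{proof}
Suppose that $B$ is such a set, and translate so that $0\in B$. There are at least $t^{300}$ vectors $\lambda\in\Z^B$ with entries in $[0,t^{1/2}]$. The polynomials $P_\lambda=\sum_{a\in B}\lambda_aF_a$ have coefficients $O(t^{33})$, so their coefficient vectors are covered by $O(t^{264})$ cubes of side $t^{-33}$. Two of them lie in the same cube. Subtracting, we find a non-zero $\lambda\in\Z^B$ such that
\[
|\lambda_b|\le t^{1/2}\quad\text{and}\quad|P_\lambda(b)|\lesssim t^{-1}\quad\text{for all }b\in B.
\]
Dividing $\lambda$ by the greatest common divisor of its entries preserves these bounds, so we may assume that this divisor is $1$.

Let $p_b$ be an integer nearest to $\lambda_b\alpha$. By \eqref{eq:near},
\[
|\lambda_b\alpha-p_b|\le|P_\lambda(b)|+\sum_{a\ne b}|\lambda_a|\,\|F_a(b)\|\lesssim t^{-1}.
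\]
It follows that the integers $p_a\lambda_b-p_b\lambda_a$ are $O(t^{-1/2})$, so they vanish. Thus $p=\ell\lambda$ for some $\ell$, and $\ell\in\Z$ because the entries of $\lambda$ have no common factor. Taking $b$ with $\lambda_b\ne0$ we get $|\alpha-\ell|\lesssim t^{-1}$, which contradicts $\|\alpha\|>1/5$.
\end{proof}

The proof of the second lemma begins with two estimates, \eqref{eq:dot} and \eqref{eq:angle}, which are versions of the Erd\H{o}s hyperbola argument \cite{E} and of \cite[Lemma 1]{IK}. We write $u\wedge v$ for the determinant of $u,v\in\R^2$.

\begin{lemma}\label{lem2}
Let $a_0,\ldots,a_7\in A$ and put $d_i=8|a_i-a_0|$. If $d_{i+1}\ge d_i^{15}$ for $i=1,\ldots,6$, then $d_1\lesssim1$.
\end{lemma}

\begin{proof}
Suppose that $d_1$ is sufficiently large. Put $x_i=8(a_i-a_0)$ and $u_i=x_i/d_i$ for $1\le i\le7$. For $i<j$ we have $u_j\cdot x_i=|x_j|-|x_j-x_i|+O(d_i^2/d_j)$. By \eqref{eq:mcmahon}, both lengths on the right are within $O(1/d_j)$ of $4\Z+1$, so
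\begin{equation}\label{eq:dot}
u_j\cdot x_i\in4\Z+O(d_i^2/d_j).
\end{equation}
Since $d_i$ is close to an odd integer, this forces $|u_j\cdot x_i|\le d_i-1/2$. Hence
\begin{equation}\label{eq:angle}
(u_i\wedge u_j)^2\ge1-|u_i\cdot u_j|\ge\frac1{2d_i}\qquad(i<j).
\end{equation}
In particular, $W=x_1\wedge x_2$ satisfies $1\le|W|\le d_2^2$.

We will show that $d_3^2$ and $d_4^2$ are very close to fractions with a small common denominator. For $5\le j<l\le7$ consider
\begin{equation}\label{eq:det}
W(u_j\wedge u_l)=(u_j\cdot x_1)(u_l\cdot x_2)-(u_j\cdot x_2)(u_l\cdot x_1).
\end{equation}
By \eqref{eq:dot}, this number is within $O(d_2^3/d_j)$ of an integer. By \eqref{eq:angle}, its absolute value is at least $(2d_j)^{-1/2}$, which is much larger than this error, so the integer is not zero. Thus the three numbers
\[
p=W(u_6\wedge u_7),\qquad q=W(u_7\wedge u_5),\qquad s=W(u_5\wedge u_6)
\]
have absolute values in $[1/2,d_2^2]$. Put
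\[
g=2pq,\qquad h=s^2-p^2-q^2,\qquad Q=g^2-h^2.
\]
Taking squared lengths in the identity $pu_5+qu_6=-su_7$ gives $h=g\,(u_5\cdot u_6)$. So $Q=g^2(u_5\wedge u_6)^2=g^2s^2/W^2$, and therefore $d_2^{-4}\lesssim Q\lesssim d_2^8$. The Gram determinant of the three planar vectors $u_5,u_6,x_i$ vanishes. After multiplication by $g^2$ this reads
\begin{equation}\label{eq:gram}
Qd_i^2=g^2(u_5\cdot x_i)^2+g^2(u_6\cdot x_i)^2-2gh\,(u_5\cdot x_i)(u_6\cdot x_i).
\end{equation}

By \eqref{eq:det} and \eqref{eq:gram}, each of $Q$, $Qd_3^2$, $Qd_4^2$ is a fixed polynomial, with integer coefficients and of degree at most $10$, in the numbers $u_j\cdot x_i$ with $i\le4<j$. These numbers are at most $d_4$ in absolute value and lie within $O(d_4^2/d_5)$ of integers. Hence
\[
\|Q\|,\ \|Qd_3^2\|,\ \|Qd_4^2\|\lesssim d_4^{11}/d_5\le d_4^{-4}.
\]
Let $N$ be the integer nearest to $Q$. The bounds on $Q$ give $1\le N\lesssim d_2^8$, and replacing $Q$ by $N$ we obtain
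\begin{equation}\label{eq:N}
\|N(d_3^2-d_4^2)\|\lesssim d_4^{-2}.
\end{equation}

On the other hand, squaring \eqref{eq:mcmahon} and keeping one more term than in \eqref{eq:square} gives $d_i^2\in\Z-\alpha+48\pi^{-4}d_i^{-2}+O(d_i^{-4})$. So
\[
N(d_3^2-d_4^2)\in\Z+Nd_3^{-2}\bigl(48\pi^{-4}+O(d_3^{-2})\bigr).
\]
Since $Nd_3^{-2}\lesssim d_2^{-22}$ is small and $N\ge1$, the left-hand side of \eqref{eq:N} is $\gtrsim d_3^{-2}$. Then $d_4\lesssim d_3$, a contradiction.
\end{proof}

We can now prove Theorem \ref{thm2}. It is enough to consider finite $A$. Fix a large absolute constant $T$ and let $A_7$ be a maximal $T$-separated subset of $A$. As in Section \ref{sec:proof}, we have $|A|\lesssim T^2|A_7|$, so it suffices to show that $|A_7|<2\cdot600^6$. Suppose otherwise.

Let $Y\subset A_7$ have at least two points, and let $\Delta\ge T$ be its diameter. By Lemma \ref{lem1}, a maximal $\Delta^{1/16}$-separated subset of $Y$ has fewer than $600$ points. Hence some disk of radius $\Delta^{1/16}$ contains at least $|Y|/600$ points of $Y$. Applying this six times, we obtain sets $A_7\supset A_6\supset\dots\supset A_1$ with $|A_1|\ge2$ whose diameters satisfy $\Delta_i\le2\Delta_{i+1}^{1/16}$.

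Fix $a_0\in A_1$, let $a_i$ be a point of $A_i$ farthest from $a_0$, and put $d_i=8|a_i-a_0|$. Then $T\le\Delta_i\le d_i\le8\Delta_i$, and so
\[
d_{i+1}\ge\Delta_{i+1}\ge(d_i/16)^{16}\ge d_i^{15}
\]
provided that $T\ge16^{16}$. As $d_1\ge T$, this contradicts Lemma \ref{lem2} once $T$ is large enough. \qed

\medskip
\noindent{\bf Remark.} The constant in Theorem \ref{thm2} is very large, and the argument does not settle Fuglede's conjecture that $|A|\le3$.

\end{document}
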